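\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsthm,enumerate,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\def\cC{\mathcal C}\def\cD{\mathcal D}\def\cE{\mathcal E}\def\cH{\mathcal H}
\def\cP{\mathcal P}\def\cQ{\mathcal Q}\def\cS{\mathcal S}\def\cU{\mathcal U}
\def\cW{\mathcal W}\def\cY{\mathcal Y}
\def\CC{\mathbb C}\def\QQ{\mathbb Q}\def\ZZ{\mathbb Z}
\def\gl{\mathfrak{gl}}\def\bx{\square}\def\E{\mathsf E}\def\T{\mathsf T}
\def\one{\mathbf 1}\def\ii{\mathrm i}\def\ep{\epsilon}\def\bnu{{\boldsymbol\nu}}
\def\sw{\mathsf w}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\ct}{ct}\DeclareMathOperator{\tr}{tr}
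\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\OS}{OS}

\title{Webs of $\cW_\infty$-algebras: existence and flop invariance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent ABSTRACT. In 2017, Proch\'azka and Rap\v{c}\'ak conjectured that copies of $\cW_{1+\infty}$ can be glued along the edges of a $(p,q)$-web to form a vertex superalgebra, and that flipping an edge changes this algebra only by free fields. A basic example is the $\mathcal N=2$ supersymmetric $\cW_\infty$-algebra, recently constructed by Creutzig, Kovalchuk, Linshaw, Song and Suh. We construct the glued algebra for every smooth toric Calabi-Yau threefold $X$ and every toric divisor $D$, at generic values of the two continuous parameters. The main step is to construct simple $\cW_{1+\infty}$-modules indexed by triples of bipartitions, together with intertwining operators that braid according to a product of three HOMFLY categories. We then prove that flopping a curve $C$ tensors the algebra with $D\cdot C$ free $bc$-systems. Up to free fermions, the algebra therefore depends only on the toric singularity and the divisor, and not on the crepant resolution.

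\section{Introduction}

The principal $\cW$-algebras of type $A$ are all quotients of one vertex algebra $\cW_\infty(c,\lambda)$ of type $\cW(2,3,\dots)$, which was constructed by Linshaw \cite{Lin}. So are the simple $Y$-algebras of Gaiotto and Rap\v{c}\'ak \cite{GR}, and this is how Creutzig and Linshaw proved their triality \cite{CL2}. The triality is manifest in the following parametrization. For $\ep_1+\ep_2+\ep_3=0$, set
\begin{equation}\label{eq:W}
\cW[\ep,\mu]=\cH\otimes\cW_\infty(c,\lambda),\qquad c=\prod_{i=1}^3\Big(\frac{\mu}{\ep_i}-1\Big),\qquad \lambda^{-1}=\prod_{i=1}^3\Big(\frac{\mu}{\ep_i}-2\Big).
\end{equation}
Here $\cH$ is the Heisenberg algebra on a field $J$ of level $-\mu/(\ep_1\ep_2\ep_3)$. This is the algebra $\cW_{1+\infty}$. Rescaling $(\ep,\mu)$ only rescales $J$.

Creutzig, Kovalchuk, Linshaw, Song and Suh \cite{CKLSS1} constructed a supersymmetric analogue $\cW^{\mathcal N=2}_\infty$ and used it to prove Ito's conjecture. They also showed that it is a conformal extension of $\cH\otimes\cW_\infty\otimes\cW_\infty$. This is one case of a much more general prediction.

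\subsection{Webs of $\cW$-algebras}
Let $X$ be the smooth toric Calabi-Yau threefold given by a unimodular triangulation of a convex lattice polygon. Its \emph{web} has a trivalent vertex $v$ for each fixed point, an edge $e$ for each invariant curve $C_e$, and a face for each prime toric divisor $F$. The two-dimensional torus preserving the volume form has tangent weights $\ep_{v,e}$ at $v$, whose sum is zero. We write $\ep_{v,F}$ for the one normal to $F$. Given a divisor $D=\sum d_FF$ and $\mu\in\CC$, put
\[
\mu_v=\mu+\sum_{F\ni v}d_F\,\ep_{v,F},\qquad \cW_v=\cW[(\ep_{v,e})_{e\ni v},\mu_v].
\]
We evaluate all weights at a point of the Lie algebra of the torus. The parameters are called \emph{generic} if $\mu$ and the two coordinates of this point are algebraically independent over $\QQ$. We assume this throughout.

Proch\'azka and Rap\v{c}\'ak \cite{PR} argued from gauge theory that each of the three legs of $\cW_v$ carries a family of degenerate modules, and that $\bigotimes_v\cW_v$ can be extended by pairing these modules along the compact edges. The result should be a two-parameter vertex superalgebra, which depends on the web and on the shifts $\rho_e=\frac12D\cdot C_e$. They also conjectured that a flip of an edge only adds decoupled free fields. The algebra $\cH\otimes\cW^{\mathcal N=2}_\infty$ corresponds to the resolved conifold with $\rho=\frac12$.

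\subsection{Main results}
Our first result constructs the modules at a vertex. A \emph{bipartition} is a pair $\nu=(\nu^+,\nu^-)$ of partitions.

\begin{theorem}\label{intro:vertex} (Lemma \ref{lem:finite} and Theorem \ref{thm:vertex})
The algebra $\cW[\ep,\mu]$ has pairwise non-isomorphic simple highest weight modules $M_{\nu_1,\nu_2,\nu_3}$, indexed by triples of bipartitions, with finite-dimensional weight spaces. Adding or removing a box is realized by a nonzero intertwining operator. Products of these operators converge, and their monodromy is given by a product $\cC_1\boxtimes\cC_2\boxtimes\cC_3$ of HOMFLY skein categories.
\end{theorem}

\begin{theorem}\label{intro:gluing} (Theorem \ref{thm:gluing})
For every $X$ and $D$, the module
\begin{equation}\label{eq:web}
\cW(X,D)=\bigoplus_{(\nu_e)}\ \bigotimes_v M_{(\nu_e)_{e\ni v}}
\end{equation}
is a simple vertex superalgebra and a conformal extension of $\bigotimes_v\cW_v$. The sum is over all labelings of the edges by bipartitions which are empty on the noncompact edges. The extension is generated by two fields $\phi_e^\pm$ of weight $1+\frac12D\cdot C_e$ for each compact edge. Its central charge is the equivariant integral $\int_X(D^3+c_2(X)D)$, where $D$ restricts to $\mu_v$ at $v$.
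\end{theorem}

The construction uses only the weights $\ep_{v,e}$ and $\mu_v$, so it is invariant under the action of $GL_2(\ZZ)$ on webs, as predicted by $S$-duality. For general $(X,D)$ the conformal weights need not be bounded below. Let $\cE(a)$ denote the $bc$-system of rank $a$.

\begin{theorem}\label{intro:flop} (Theorem \ref{thm:flop})
Let $X'$ be the flop of $X$ along an invariant $(-1,-1)$-curve $C$, and let $D'$ be the strict transform of $D$. Suppose that $a=D\cdot C\geq0$. Then
\[
\cW(X',D')\cong\cW(X,D)\otimes\cE(a)
\]
as graded vertex superalgebras, where the generators $b$, and likewise the generators $c$, of $\cE(a)$ have weights $1-\frac a2,2-\frac a2,\dots,\frac a2$.
\end{theorem}

Since a flop changes the sign of $D\cdot C$, the assumption $a\geq0$ is no restriction. Any two unimodular triangulations of a convex lattice polygon are connected by flips \cite{Law}, so we obtain

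\begin{corollary}
If $X$ and $X'$ are toric crepant resolutions of the same affine Gorenstein toric threefold, and $D'$ is the strict transform of $D$, then $\cW(X,D)\otimes\cE(n)\cong\cW(X',D')\otimes\cE(n')$ for some $n,n'$.
\end{corollary}

Along the way we identify the conifold algebra, for every $\rho\in\frac12\ZZ$, with a large rank limit of cosets of hook-type $\cW$-algebras; see Theorem \ref{thm:conifold}.

\subsection{Earlier work}
The closest result is in the sequel \cite{CKLSS2} to \cite{CKLSS1}. It proves the flip duality for the conifold with $\rho=\pm\frac12$, for one-parameter quotients with a vanishing label. That paper also formulates the expected action of three braided categories at a vertex, and notes that neither the general gluing nor the two-parameter algebras for other $\rho$ were available. In physics, gluings of two vertices were studied using affine Yangians in \cite{GLP,LL}. Butson \cite{Bu} attaches free field algebras to toric divisors by a different method, which we do not compare with ours. Gluing along a braid-reversed equivalence is developed in \cite{CKM,Mo} and underlies the proposals of \cite{CG,FG,FrG}. Those gluing theorems start from vertex tensor categories of modules, and no such category with three legs was known for $\cW_{1+\infty}$.

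\subsection{Method and scope}
The coset construction \cite{ACL} makes any \emph{two} legs of a vertex visible, but never all three. Our main observation is that two are enough. We encode a leg by certain $\cW$-valued rational functions of several points. Locality of such functions is a pairwise condition, and a version of Dong's lemma multiplies any number of them. We then recover the modules from their correlation functions. For the flop we use the translation isomorphism of Arakawa, Creutzig and Feigin \cite{ACF}, which extends the Urod construction of \cite{BFL}. It is compatible with one external leg of the conifold at a time, and we show that the four isomorphisms so obtained differ by automorphisms that extend to the web.

We do not treat the truncations at special parameters, flips along $(0,-2)$-curves, or the universal property of the glued algebras.

\subsection{Organization}
Section \ref{sec:prelim} contains preliminaries. In Section \ref{sec:lines} we construct the conformal blocks of the three legs, and in Section \ref{sec:vertex} the modules. The web algebras are constructed in Section \ref{sec:gluing}. Section \ref{sec:conifold} treats the conifold, and Section \ref{sec:flop} proves flop invariance.

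\section{Preliminaries}\label{sec:prelim}

\subsection{Multilocal elements}
Let $U$ be a vertex superalgebra with translation operator $T$. A \emph{multilocal element} of $U$ is a series
\[
F(x)\in U[[x_1,\dots,x_n]]\big[(x_k-x_l)^{-1}\big],\qquad TF=\textstyle\sum_k\partial_kF.
\]
An example is $u_1(x_1)\cdots u_n(x_n)\one$, and we abbreviate $u(x)\one$ to $u(x)$. All our multilocal elements are homogeneous for conformal weight, so their matrix coefficients are rational functions. We call $F(x)$ and $G(y)$ \emph{local of order $r$} if
\[
\textstyle\prod_{k,l}(z+x_k-y_l)^r\;Y(F(x),z)G(y)
\]
contains no negative powers of $z$.

\begin{lemma}\label{lem:dong}
If $F_1,\dots,F_p$ are pairwise local, there is a unique multilocal element $F_1\cdots F_p$ whose value at $(x^1+z_1,\dots,x^p+z_p)$ has the expansion
\[
Y(F_1(x^1),z_1)\cdots Y(F_p(x^p),z_p)\one.
\]
This product is supercommutative and associative. Its pole orders are bounded by those of the factors and by the orders of locality.
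\end{lemma}

\begin{proof}
Let $P$ be the product of all factors $(z_a+x^a_k-z_b-x^b_l)^{r_{ab}}$ with $a<b$. By the commutator formula, applied coefficientwise in $x$, the polynomial $P$ kills the supercommutator of any two of the fields $Y(F_a(x^a),z_a)$. After multiplying the displayed series by $P$, we can thus move any field next to $\one$, so the result is a power series in all $z_a$. It is killed by $\partial_{z_a}-\sum_k\partial_{x^a_k}$, so it is a function of the $x^a_k+z_a$. Now put $z=0$ and divide by $P$. Putting only $z_2=\dots=z_p=0$ shows that $F_1$ is local with $F_2\cdots F_p$, and that their product is $F_1\cdots F_p$.
\end{proof}

If $F$ is local with every $u(z)$, we define its \emph{descendants} by
\[
u_{(n)}^{[k]}F=\Res_{z=x_k}(z-x_k)^n\,u(z)\cdot F(x).
\]
These operations are linear over functions of $x$. On $u_1(x_1)\cdots u_n(x_n)\one$ they replace $u_k$ by $u_{(n)}u_k$, up to the usual sign.

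\subsection{The algebra $\cW_\infty$ and its box modules}
Recall from \cite{Lin} that $\cW_\infty(c,\lambda)$ is freely generated by a Virasoro field $L$, a primary field $W=W^3$, and $W^{s+1}=W_{(1)}W^s$ for $s\geq3$. It is defined over $\QQ[c,\lambda]$, is simple for generic parameters, and has an automorphism $W\mapsto-W$. We write $\cW=\cW[\ep,\mu]$, with conformal vector $\omega$. Its character is $M(q)=\prod_{n\geq1}(1-q^n)^{-n}$. For $\{i,j,k\}=\{1,2,3\}$, put $h_i=\frac12+\frac{\mu}{2\ep_i}$.

The next lemma follows the analysis of minimal representations in \cite{GG}.

\begin{lemma}\label{lem:box}
Let $B$ be a $\cW$-module with character $q^{h_i}M(q)/(1-q)$, on which $J_0=1/\ep_i$. Let $b$ be its top vector and let $W_0b=\sw b$. Then $\sw^2$ is nonzero and depends only on $\ep,\mu,i$. The highest weight of $b$ is determined by $\sw$.
\end{lemma}

\begin{proof}
Removing the Fock module leaves a $\cW_\infty$-module with graded dimensions $1,1,2,\dots$ and top weight $h=(\mu-\ep_j)(\mu-\ep_k)/(2\mu\ep_i)$. The Virasoro determinants at levels $1$ and $2$ do not vanish at $(c,h)$. Hence
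\[
W_{-1}b=\sw\,\alpha L_{-1}b,\qquad W_{-2}b=\sw(\beta L_{-2}+\gamma L_{-1}^2)b,
\]
where $\alpha,\beta,\gamma$ are found by applying $L_1,L_1^2,L_2$ and depend only on $(c,h)$. The OPE of $W$ with itself gives $[W_2,W_{-2}]-2[W_1,W_{-1}]=2L_0$. Applied to $b$, this reads $\sw^2R(c,h)=2h$ for some function $R$, which proves the first claim.

For $u=W^s$, the commutator formula gives $W^{s+1}_0b=u_2W_{-2}b-u_1W_{-1}b$. Substituting the above expressions and commuting the Virasoro modes to the left, we express this through zero modes of elements of weight at most $s$. The second claim follows by induction.
\end{proof}

\subsection{Large rank limits}
We pass from integral to complex rank by ultraproducts, following an idea of Deligne \cite{De}. Fix a nonprincipal ultrafilter on $\mathbb N$. If $\kappa,t\in\CC$ are algebraically independent, there is a field isomorphism from the ultrapower of $\CC$ to $\CC$ that sends the constant sequence $\kappa$ to $\kappa$ and the sequence $(N)$ to $t$. The \emph{limit} of a sequence of graded vertex superalgebras, modules or intertwining operators is their degreewise ultraproduct. We use it only when the degrees are uniformly bounded below and the dimensions in each degree are bounded. Algebraic identities pass to the limit. Analytic arguments will be applied only after taking limits.

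Let $V_N^\kappa$ be the affine vertex algebra of $\gl_N$ for the form $(\kappa-N)\tr xy+\tr x\tr y$. Denote its identity current by $I$ and its Weyl modules by $V^\kappa_\nu$, where $\nu$ is a bipartition. Let $\bx^+=\CC^N$ and let $\bx^-$ be its dual. Since $\kappa$ is irrational, all $V_N^\kappa$-modules below are direct sums of Weyl modules, and these are simple. We use two operations on such modules.

First, $M\otimes\cE(N)$ is a $V_N^{\kappa+1}$-module. We denote the fermions by $\psi^\pm\in\bx^\pm$, and the space of $\gl_N[z]$-invariants by $\T_\cE(M)$.

Second, let $H_a$ be quantum Hamiltonian reduction for the nilpotent of type $(a,1^N)$ in $\gl_{N+a}$, with its Dynkin grading $x_0$ \cite{KW}. For $a=0$, put $H_0(M)=M\otimes\cS(N)$, where $\cS(N)$ is the $\beta\gamma$-system. The algebra $H_a(V^\kappa_{N+a})$ is simple \cite[Theorem 3.6]{CL2}. It is freely generated by the currents of $V_N^{\kappa-1}$, even fields $G^\pm\in\bx^\pm$ of weight $\frac{a+1}2$, and invariant fields of weights $1,\dots,a$. Let $\T_a(M)$ be the space of $\gl_N[z]$-invariants in $H_a(M)$.

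\begin{proposition}\label{prop:cosets}
There are isomorphisms
\[
\lim\T_\cE(V_N^\kappa)\cong\cW[(\kappa+1,-\kappa,-1),-t],\qquad
\lim\T_a(V^\kappa_{N+a})\cong\cW[(\kappa-1,-\kappa,1),a(\kappa-1)-t].
\]
In both cases $J=I'/\ep_1+I/\ep_2$, where $I'$ is the identity current of the algebra $V_N^{\kappa\pm1}$. The limit of the multiplicity space of $V_{\bx^+}^{\kappa\pm1}$ satisfies the hypotheses of Lemma \ref{lem:box} for $i=1$, and $\lim\T(V^\kappa_{\bx^+})$ satisfies them for $i=2$. For $\bx^-$ the same holds with $-J$ in place of $J$. In the first case, the two $W_0$-eigenvalues satisfy
\[
\sw_1g(\ep_1)=\sw_2g(\ep_2),\qquad g(s)=s(\mu-s)(\mu-2s).
\]
\end{proposition}

\begin{proof}
At finite rank, the cosets are quotients of \eqref{eq:W} with $t$ replaced by $N$. This is \cite[Main Theorem 2]{ACL} together with \cite{Lin} in the first case, and \cite[Theorem 6.1]{CL2} in the second. The current $J$ has the stated level and charges by direct computation.

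The multiplicity of a Weyl module is read off by dividing by the character of $V_N^{\kappa\pm1}$. For a graded superspace $A$ and large $N$, classical invariant theory gives
\begin{equation}\label{eq:mult}
\Hom_{GL_N}\big(\nu,\Sym(\bx^+\otimes A\oplus\bx^-\otimes A)\big)\cong\Sym(A\otimes A)\otimes S_{\nu^+}A\otimes S_{\nu^-}A.
\end{equation}
We apply this with $A$ odd of character $q^{1/2}/(1-q)$, or even of character $q^{(a+1)/2}/(1-q)$. For $a\geq1$ we also use that $H_a$ is exact on Weyl modules \cite[Section 3]{ACF}, so that the character of $H_a(V^\kappa_{\bx^\pm})$ is that of $H_a(V_{N+a}^\kappa)$ times $q^{(N+a)/2\kappa}$ times the character of $\bx^\pm$ graded by $-x_0$. All the asserted characters follow, and hence so do the two isomorphisms.

In the first case $\mu=N\ep_3$. By \cite[Main Theorem 3]{ACL}, the two top vectors have Harish-Chandra parameters $-\ep_3\rho+\ep_2\varpi_1$ and $-\ep_3\rho+\ep_1\varpi_1$, up to a common factor. The eigenvalue of $W_0$ is a multiple of the cubic power sum, whose value at $-\ep_3\rho+s\varpi_1$ is $\frac{(N-1)(N-2)}{2N^2}g(s)$.
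\end{proof}

After rescaling, the first case applies to any generic $\cW$ and any ordering of the three indices. So we can choose the signs in Lemma \ref{lem:box} such that $\sw_ig(\ep_i)$ is independent of $i$. We call the resulting three highest weights \emph{standard}.

Suppose that $b^\pm$ are top vectors of two modules, that $b^+$ is standard of type $i$, and that $\cY$ is an intertwining operator into $\cW$ with $\cY(b^+,z)b^-=z^{-2h_i}(\one+\cdots)$. By the symmetries of intertwining operators \cite[Section 5]{FHL}, the series
\[
\Omega_i(x,y)=e^{yT}\cY(b^+,x-y)b^-
\]
depends only on the highest weight of $b^+$. We call it the $i$th \emph{Wilson line}.

\subsection{HOMFLY categories}
Let $t$ and $\hbar$ be algebraically independent. Deligne's category $\mathrm{Rep}(GL_t)$ is semisimple, with simple objects indexed by bipartitions \cite{De}. For a word $w$ in $\{+,-\}$, the space $H_w=\Hom(1,\bx^w)$ has a basis of matchings, and it is the limit of the corresponding spaces for $GL_N$. The object $\bx^\pm\otimes\nu$ is the multiplicity-free sum of the bipartitions obtained by adding a box to $\nu^\pm$ or removing one from $\nu^\mp$. On these summands the Casimir tensor $C$ acts by $\ct$ and $-t-\ct$, respectively, where $\ct$ is the content of the box.

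Consider the Knizhnik-Zamolodchikov (KZ) equations
\begin{equation}\label{eq:KZ}
\partial_ks=\hbar\sum_{l\neq k}\frac{C_{kl}}{x_k-x_l}\,s;
\end{equation}
see \cite{EMVZ} for complex rank. All eigenvalues of the residues lie in $\hbar(\ZZ+\ZZ t)$, so there are no resonances. Drinfeld's construction \cite[Section 1.4]{BK} therefore turns $\mathrm{Rep}(GL_t)$ into a braided category $\cD(t,\hbar)$ with a twist. Each $\tau\in\Hom(1,\bx^w)$ determines a solution $s_\tau$ on $x_1>\dots>x_n$, through its asymptotics in the zone given by a bracketing of $w$. Analytic continuation of $s_\tau$ is the action of braids on $\tau$.

Let $\OS(\zeta,\vartheta)$ be the additive Karoubi envelope of the HOMFLY skein category. It is the universal ribbon category with an object $\bx^+$ whose braiding $\sigma$ satisfies $\sigma-\sigma^{-1}=\zeta$ and whose twist is $\vartheta$. Its spaces $\Hom(1,\bx^w)$ have bases consisting of braids applied to $\cup^{\otimes k}$, one for each matching. It is semisimple if $\zeta=q-q^{-1}$, where $q$ is not a root of unity, and $\vartheta\notin\pm q^\ZZ$. For these facts see \cite{Br}.

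\begin{lemma}\label{lem:homfly}
The monodromy of \eqref{eq:KZ} on the two-dimensional space $\Hom(\bx^\pm,\bx^\pm\otimes\bx^\mp\otimes\bx^\pm)$ is irreducible. Moreover $\cD(t,\hbar)\simeq\OS(2\ii\sin\pi\hbar,e^{\pi\ii\hbar t})$.
\end{lemma}

\begin{proof}
On this space $C_{12}$ and $C_{23}$ have eigenvalues $0,-t$, the eigenvalues of $C_{13}$ are $\pm1$, and the sum of the three is $-t$. A common eigenvector of the monodromies would give $\hbar(nt\pm1)\in\ZZ$ for some integer $n$, which is impossible.

In particular, the vacuum line for $C_{12}$ is not the other eigenline for $C_{23}$. This says that the zigzag compositions are nonzero, so $\cD(t,\hbar)$ is a ribbon category. The universal property gives a functor from $\OS$. It is faithful because $\OS$ is semisimple, and it is an equivalence because the dimensions of the morphism spaces agree.
\end{proof}

The category $\OS$ is graded by the parity of word length. Changing the sign of the twist on odd objects shows that the braided category $\OS(\zeta,\vartheta)$ depends only on $(\zeta,\vartheta^2)$. Changing the sign of the braiding between odd objects replaces $\zeta$ by $-\zeta$. To the $i$th leg of $\cW$ we attach
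\[
\cC_i=\OS\big(-2\ii\sin(\pi\ep_j/\ep_i),\ e^{\pi\ii\mu/\ep_i}\big).
\]
This does not depend on the choice of $j\neq i$. To label its simple objects we fix $j$, and put $\hbar_i=\ep_j/\ep_i$ and $t_i=\mu/\ep_j$.

\section{Conformal blocks of the three legs}\label{sec:lines}

\subsection{Models of a leg}
Let $\cD^{ch}_N=\bigoplus_\nu V^\kappa_\nu\otimes V^{-\kappa}_\nu$ be the algebra of chiral differential operators on $GL_N$ \cite{Zh}, with the second action twisted by the Chevalley involution. It contains the matrix coefficients of $\bx^\pm$ as mutually commuting fields of weight zero. Contracting them with $\psi^\mp$ gives free fermions $\chi^\pm\in\T_\cE(\cD_N^{ch})$, where $\T_\cE$ is taken for the first action.

A \emph{model} is one of the following sequences of algebras $\cP_N$, with a distinguished affine subalgebra of level $\ell$ and distinguished primary fields $b^\pm\in\bx^\pm$:
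\begin{enumerate}[(a)]
\item $V^\kappa_N\otimes\cE(N)$, with $\ell=\kappa+1$ and $b^\pm=\psi^\pm$;
\item $H_a(V^\kappa_{N+a})$, with $\ell=\kappa-1$ and $b^\pm=G^\pm$;
\item $\T_\cE(\cD^{ch}_N)$, with $\ell=-\kappa$ and $b^\pm=\chi^\pm$.
\end{enumerate}
Write $\cP_N=\bigoplus_\nu V^\ell_\nu\otimes P_{N,\nu}$. By Proposition \ref{prop:cosets}, the limit of the cosets $P_{N,\emptyset}$ is an algebra $\cW$, and $B^\pm=\lim P_{N,\bx^\pm}$ has top vector $b^\pm$. We call $\cP_N$ a model \emph{of the $i$th leg} if the identification with $\cW$ is chosen so that $b^+$ is standard of type $i$. Put $\hbar=-1/\ell$, and change the sign of the braiding of $\cD(t,\hbar)$ if $b^\pm$ is odd. In all three cases Lemma \ref{lem:homfly} identifies the result with $\cC_i$.

Let $\E:\cP_N\to P_{N,\emptyset}$ be the projection onto the coset, and define
\[
F_w(x)=\lim\ \E\big(b^{w_1}(x_1)\cdots b^{w_n}(x_n)\one\big).
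\]
We regard $F_w$ as a linear map from $H_w$ to the multilocal elements of $\cW$. It is supersymmetric, its pole orders are bounded independently of $w$, and it is local with each $u(z)$ of order at most the weight of $u$. The Sugawara construction gives
\begin{equation}\label{eq:sugawara}
\partial_kF_w=L_{-1}^{[k]}F_w-\hbar\sum_{l\neq k}\frac{F_wC_{kl}}{x_k-x_l},
\end{equation}
where $L_{-1}=\omega_{(0)}$. So the \emph{blocks} $Z_\tau=F_w\,s_\tau$, for $\tau\in\Hom_{\cC_i}(1,\bx^w)$, satisfy $\partial_kZ_\tau=L^{[k]}_{-1}Z_\tau$. Their analytic continuation is given by the braiding of $\cC_i$. The two-point function of $b^\pm$ is nonzero in each model, so we can normalize the identification with $\cC_i$ by $Z_\cup=\Omega_i$.

\begin{proposition}\label{prop:oneleg}
\begin{enumerate}
\item As expansions for large $z$, we have $Z_{\tau'\otimes\tau''}(x+z,y)=Y(Z_{\tau'}(x),z)Z_{\tau''}(y)$.
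\item The blocks $Z_\tau$ do not depend on the model of the leg. If $F_w$ and $F_w'$ come from two models, then $F_w'=F_wR$ for a matrix $R(x)$ of translation invariant rational functions with poles only on the diagonals.
\end{enumerate}
\end{proposition}

\begin{proof}
At irrational level, intertwining operators among Weyl modules correspond bijectively to $GL_N$-maps among their top levels. Hence each component of the vertex operator of $\cP_N$ is a finite sum $\sum\cY\otimes\cY'$, where $\cY$ runs over a basis of intertwining operators among Weyl modules and $\cY'$ is an intertwining operator for the coset. Fix a bracketing of $w$, and a basis of $H_w$ given by fusion trees $\gamma$. The vacuum coefficients of the compositions of the $\cY$ form the basis $s_\gamma^\vee$ dual to $s_\gamma$ \cite{TK}. So at finite rank, the expansion of $F_w$ in the corresponding zone is
\begin{equation}\label{eq:trees}
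F_w=\sum_\gamma Z^\gamma\otimes s_\gamma^\vee,
\end{equation}
where $Z^\gamma$ is the composition of the $\cY'$. Thus $Z^\gamma=F_ws_\gamma$. If both halves of $\gamma$ fuse to the vacuum, the last operator $\cY'$ is the vertex operator of the coset, which gives (1) at finite rank. The exponents and coefficients of $s_\gamma$ are rational in $\kappa$ and $N$, so the identity passes to the limit.

By (1), $Z_{\cup^{\otimes k}}$ is determined by $\Omega_i$. Every block is a linear combination of analytic continuations of this one, so it is independent of the model. Hence $F_w'=F_wR$ with $R=\sum_\gamma s_\gamma\otimes s_\gamma'^\vee$. This matrix is single-valued and has moderate growth, so it is rational.
\end{proof}

\subsection{Three legs at once}
Fix a model of type (a) for each leg, and denote the resulting elements by $F_{i,w}$.

\begin{proposition}\label{prop:local}
For $i\neq j$, the components of $F_{i,w}$ and $F_{j,w'}$ are local of order $1$.
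\end{proposition}

\begin{proof}
We may assume that $(i,j)=(1,2)$ in the first case of Proposition \ref{prop:cosets}. The algebra $\cD_N^{ch}\otimes\cE(N)$, which also appears in \cite{CG,FrG}, contains commuting copies of $V_N^{\kappa+1}$ and $V_N^{-\kappa}$. Let $\E_1$ and $\E_2$ be the projections onto their commutants. The commutant of the second is the model (a), and the commutant of the first is the model (c). By Proposition \ref{prop:cosets}, one identification of the common coset makes both $\psi^+$ and $\chi^+$ standard.

Each projection is linear over the commutant onto which it projects. So for $p$ in model (a) and $p'$ in model (c),
\[
\E_1\E_2\big(Y(p,z)p'\big)=Y(\E_1p,z)\,\E_2p'.
\]
Take for $p$ a product of fields $\psi^\pm$ and for $p'$ a product of fields $\chi^\pm$. The OPE of $\psi^\pm$ with $\chi^\pm$ has at most a simple pole, which proves the claim for these two models. The general case follows from Proposition \ref{prop:oneleg}(2).
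\end{proof}

Let $\cC=\cC_1\boxtimes\cC_2\boxtimes\cC_3$. From now on a \emph{word} may contain the box letters $i^\pm$, which stand for the objects $\bx_i^\pm$ of $\cC$, and homogeneous elements $u\in\cW$, which stand for the unit object. Let $w_i$ be the subword of $w$ belonging to the $i$th leg. By Lemma \ref{lem:dong} we can form the product
\[
R_w=F_{1,w_1}\cdot F_{2,w_2}\cdot F_{3,w_3}\cdot\prod_{w_k\in\cW}w_k(x_k).
\]
For $\tau=\tau_1\otimes\tau_2\otimes\tau_3\in\Hom_\cC(1,\bx^w)$, define $Z_\tau=R_w(s_{\tau_1}\otimes s_{\tau_2}\otimes s_{\tau_3})$, and extend linearly.

\begin{theorem}\label{thm:blocks}
The blocks $Z_\tau$ have the following properties.
\begin{enumerate}[{\rm(Z1)}]
\item Their analytic continuation is given by the braiding of $\cC$.
\item The pole order of $R_w$ along $x_k=x_l$ is bounded in terms of the letters $w_k,w_l$.
\item Two letters from $\cW$ have the OPE of $\cW$. At a letter $i^\pm$, the singular part of $\omega(z)\cdot Z_\tau$ is $\big(h_i(z-x_k)^{-2}+(z-x_k)^{-1}\partial_k\big)Z_\tau$.
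\item Suppose that $\tau$ is obtained by inserting $\tau'\in\Hom(1,\bx^{w'})$ into $\tau''$ at consecutive positions, placed at the points $z+x'$. Then the expansion of $Z_\tau$ for small $x'$ is obtained from $Z_{\tau''}$ by inserting the coefficients of $Z_{\tau'}(x')$ as letters at $z$.
\item If $w$ consists of box letters, then $\tau\mapsto Z_\tau$ is injective.
\end{enumerate}
\end{theorem}

\begin{proof}
Properties (Z1) and (Z2) follow from Lemma \ref{lem:dong}. Property (Z3) holds for a single leg by \eqref{eq:sugawara}. The product is associative, and multiplication by the remaining factors commutes with derivatives and expansions in the variables of one factor. So (Z3) holds in general.

For a single leg, (Z4) is Proposition \ref{prop:oneleg}(1) when $z$ is large, and it holds for all $z$ by analytic continuation. By associativity again, it holds whenever $w'$ involves only one leg. In general, we first collapse the letters of $w'$ belonging to each leg to a separate point, and then merge the resulting letters from $\cW$ by their OPE. The same procedure computes the expansion of $Z_{\tau'}$, which proves (Z4).

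Suppose that $Z_\tau=0$. The same is true after applying any braid to $\tau$. If the first two letters are $i^+i^-$, the monodromy around $x_1=x_2$ separates the component $\cup\otimes\tau''$ of $\tau$. By (Z4), the leading coefficient of its block is $Z_{\tau''}$, which must vanish. By induction, $\tau$ is killed by every braid followed by caps. These morphisms span $\Hom(\bx^w,1)$, and $\cC$ is semisimple, so $\tau=0$.
\end{proof}

\begin{corollary}\label{cor:independent}
In any model, the components of $F_w$ are linearly independent over functions of $x$.
\end{corollary}

\begin{proof}
If $F_wg=0$ for a local $H_w$-valued function $g$, then also $(L_{-1}^{[k]}F_w)g=0$. By \eqref{eq:sugawara}, the kernel of $F_w$ is therefore preserved by the KZ connection. If it were nonzero it would contain some $s_\tau\neq0$, contradicting (Z5).
\end{proof}

\section{The modules at a vertex}\label{sec:vertex}

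\subsection{Construction}
We recover the modules from the blocks, in the manner of the Wightman reconstruction theorem. The simple objects of $\cC$ are the triples $\bnu$ of bipartitions. Draw an arrow $\alpha:\bnu\to\bnu'$ of type $i^\pm$ whenever $\bnu'$ occurs in $\bx_i^\pm\otimes\bnu$, and fix a nonzero morphism $f_\alpha:\bnu'\to\bx_i^\pm\otimes\bnu$. The \emph{exponent} $e(\alpha)$ is $\hbar_i\ct$ if $\alpha$ adds a box, and $-\hbar_i(t_i+\ct)$ if it removes one. Distinct arrows of the same type out of $\bnu$ have distinct exponents modulo $\ZZ$. We also regard each homogeneous $u\in\cW$ as a loop of exponent $0$ at every $\bnu$.

A path $\gamma=\alpha_1\cdots\alpha_n$ from $\bnu$ to $\bnu'$, read from right to left, gives a morphism $f_\gamma:\bnu'\to\bx^w\otimes\bnu$. For fixed $w$ these form a basis. If $\gamma$ is closed at $\emptyset$, the vacuum coefficient of $Z_{f_\gamma}$ has a convergent expansion for $|x_1|>\dots>|x_n|$, in the powers $x_k^{r_k}$ with $r_k\in e(\alpha_k)+\ZZ$.

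A \emph{monomial} is an expression $\alpha_1[r_1]\cdots\alpha_n[r_n]$ along a path. The \emph{value} of a monomial closed at $\emptyset$ is the coefficient of $\prod x_k^{r_k}$ in this expansion. Each monomial from $\bnu$ to $\emptyset$ thus defines a \emph{test functional} on the span of the monomials from $\emptyset$ to $\bnu$. Let $M_\bnu$ be the quotient of this span by the common kernel of the test functionals. Concatenation defines series
\[
b_\alpha(x)=\sum_r\alpha[r]\,x^r:\ M_\bnu\longrightarrow M_{\bnu'}\{x\}.
\]
Write $b_{f_\gamma}(x)=b_{\alpha_1}(x_1)\cdots b_{\alpha_n}(x_n)$, and define $b_f(x)$ for all $f$ by linearity.

Consider a block in which the innermost variables form a fixed path from $\emptyset$. By (Z2), its total degree in these variables is bounded below independently of the outer letters. So $b_\alpha(x)m$ is truncated from below for each $m$. By (Z2) and (Z3), the loops $u$ make $M_\bnu$ a $\cW$-module, each $b_\alpha(x)$ is local with the fields of $\cW$, and
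\begin{equation}\label{eq:primary}
[L_n,b_\alpha(x)]=x^n\big(x\partial_x+(n+1)h_i\big)b_\alpha(x).
\end{equation}
In particular $L_0$ is diagonalizable on $M_\bnu$. Its eigenvalues are congruent modulo $\frac12\ZZ$ to
\begin{equation}\label{eq:weight}
\sum_i\sum_\pm\Big(\frac{\mu}{2\ep_i}|\nu_i^\pm|+\hbar_i\ct(\nu_i^\pm)\Big),
\end{equation}
where $\ct$ now denotes the sum of the contents. This is irrational unless $\bnu$ is empty. By (Z4) and the simplicity of $\cW$, we have $M_\emptyset=\cW$. By (Z5), the product $b_{f_\gamma}(x)\one$ is nonzero for every path $\gamma$ of box arrows from $\emptyset$. Hence all $M_\bnu$, and all $b_\alpha$ for box arrows, are nonzero.

\begin{lemma}\label{lem:finite}
Fix a homogeneous $m\in M_\bnu$, a word $w$, and a weight space of $M_{\bnu'}$. The components in this weight space of the coefficients of $b_f(x)m$ span a finite-dimensional space, in which $b_f(x)m$ converges. Its analytic continuation in $(\CC^\times)^n$ is given by the action of braids on $f$. If $\bnu'=\bnu$ and $f=\tau\otimes1$, its expansion for all $x_k$ near $z$ is $Y(Z_\tau(x-z),z)m$.
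\end{lemma}

\begin{proof}
Let $\ell$ be a test functional on the weight space. The function $\ell(b_f(x)m)$ is obtained from blocks by taking Fourier coefficients in the outer and inner variables, over very large and very small circles. So it converges, its monodromy is given by (Z1), and its expansion near $z$ is given by (Z4).

It is homogeneous of a fixed degree by \eqref{eq:primary}. Its growth along $x_k=x_l$ is bounded by (Z2), and its growth along $x_k=0$ is bounded by lower truncation. Both bounds are independent of $\ell$. Dividing by a fundamental solution of the KZ equations with $\bnu$ placed at the origin, we get a rational function of fixed degree with bounded denominator. Such functions form a finite-dimensional space. Since test functionals separate vectors, the lemma follows.
\end{proof}

\subsection{Structure of the modules}

\begin{theorem}\label{thm:vertex}
The $M_\bnu$ are pairwise non-isomorphic simple highest weight modules with finite-dimensional weight spaces. Each $b_\alpha$ of type $i^\pm$ extends to an intertwining operator $B_i^\pm\times M_\bnu\to M_{\bnu'}\{x\}$. If only $\nu_i=\nu$ is nonempty, then
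\begin{equation}\label{eq:onelegchar}
\ch M_\bnu=M(q)\prod_\pm q^{\frac{\mu}{2\ep_i}|\nu^\pm|+\hbar_i\ct(\nu^\pm)}\,s_{(\nu^\pm)^T}(q^{1/2},q^{3/2},\dots).
\end{equation}
\end{theorem}

\begin{proof}
\emph{Simplicity.} Let $m\in M_\bnu$ be nonzero and homogeneous. By Lemma \ref{lem:finite}, each weight component of $b_{\tau\otimes1}(x)m$ is an analytic function with values in a finite-dimensional space, whose expansion near the diagonal lies in $\cW m$. So all its values lie in $\cW m$. Distinct paths contribute distinct powers of the variables. Hence the coefficients of $b_{f_\gamma}(x)m$ lie in $\cW m$ whenever $f_\gamma$ occurs in some $\tau\otimes1$.

This applies to every loop $\gamma=\gamma'\gamma''$ at $\bnu$ that passes through $\emptyset$. Indeed, let $\tau$ be the coevaluation of $\bnu$, followed by $f_{\gamma'}$ on one factor and by the mate of $f_{\gamma''}$ on the other. By rigidity, the component of $\tau\otimes1$ through $\emptyset$ is a nonzero multiple of $f_\gamma$. Now $M_\emptyset=\cW$ is simple, so there is a combination $m''$ of monomials from $\bnu$ to $\emptyset$ with $m''m=\one$. Every monomial $m'\in M_\bnu$ therefore satisfies $m'=m'm''m\in\cW m$.

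\emph{Distinctness.} The series $Y(\Omega_i(x_1-z,x_2-z),z)$ on $M_\bnu$ depends only on the isomorphism class of the module. It continues to $b_{\cup\otimes1}(x_1,x_2)$. Under duality, $\cup\otimes1$ corresponds to the identity of $\bx_i^-\otimes\bnu$, so every path of length two of this type occurs in it. By (Z5), each such path contributes a nonzero term. The exponents at $x_2=0$ are thus, modulo $\ZZ$, those of all arrows of type $i^-$ out of $\bnu$. Exchanging $x_1$ and $x_2$ gives those of type $i^+$. So we recover the contents of the addable and removable boxes of $\nu_i^\pm$, and these determine $\bnu$.

\emph{Finiteness.} We claim that in model (a),
\begin{equation}\label{eq:C1}
B^\pm=\CC[L_{-1}]b^\pm+\mathrm{span}\{u_{(-1)}b'\mid u\in\cW\text{ of positive weight},\ b'\in B^\pm\}.
\end{equation}
Since $V^\kappa_N$ is simple, the projection $V_N^\kappa\otimes\cE(N)\to\cE(N)$ maps the space of primary vectors bijectively onto $\cE(N)$. In a primary vector, the terms containing $r$ currents have coefficients of order $\kappa^{-r}$. So as $\kappa\to\infty$, the action of the coset on primary vectors tends to the action of $\cE(N)^{GL_N}$ on $\cE(N)$, as in \cite{CL1}. For the latter action, \eqref{eq:C1} follows from the first fundamental theorem of invariant theory. It therefore holds for transcendental $\kappa$, and it passes to the limit in $N$.

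In particular $b^\pm$ generates $B^\pm$. For $b'\in B^\pm$, define $b'_\alpha(x)$ from $b_\alpha(x)$ by the usual residue formula. In a block, this amounts to taking a descendant of $F_{i,w}$, which depends only on $b'$. So $b'\mapsto b'_\alpha(x)$ is a well-defined intertwining operator.

We now use an argument of Nahm \cite{Na}. Fix a path $\gamma$ of box arrows from $\emptyset$ to $\bnu$. The coefficients of the products $b'_{1,\alpha_1}(x_1)\cdots b'_{n,\alpha_n}(x_n)\one$ span a nonzero submodule, so they span $M_\bnu$. If some $b'_k$ has the form $u_{(-1)}b''$, move the creation part of $u(x_k)$ to the left and the annihilation part to the right. The commutators are products of the same kind with smaller total level. By \eqref{eq:C1} and induction, $M_\bnu$ is spanned by creation operators applied to the coefficients of $b_{f_\gamma}(x)\one$. By (Z2) and Lemma \ref{lem:finite}, the span of these coefficients has weights bounded below and finite-dimensional weight spaces. So the same holds for $M_\bnu$. The Zhu algebra of $\cW$ is commutative \cite{Lin}, so $M_\bnu$ is a highest weight module.

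\emph{Characters.} In model (a), let $P_\nu=\lim P_{N,\nu}$. By \eqref{eq:trees}, products of the intertwining operators $B^\pm\times P_\nu\to P_{\nu'}$ along closed paths are our blocks. The algebra $V^\kappa_N\otimes\cE(N)$ is spanned by creation operators of $V_N^{\kappa+1}$ applied to $\cE(N)$. So each primary vector is the primary component of a polynomial in fermion modes, and each weight space of $P_{N,\nu}$ is spanned by a set of monomials that is bounded independently of $N$. Dually, products of fermion modes followed by the vacuum functional separate primary vectors, because these embed in $\cE(N)$. Hence $P_\nu\cong M_\bnu$, and \eqref{eq:onelegchar} follows from \eqref{eq:mult}.
\end{proof}

\section{Gluing}\label{sec:gluing}

\subsection{One edge}
Let $e$ be a compact edge with endpoints $v,\bar v$. Choose a face $F$ adjacent to $e$, use it to label the simple objects at both ends, and put $n_e=F\cdot C_e$. We have $\ep_{\bar v,e}=-\ep_{v,e}$, and localization on $C_e$ gives
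\begin{equation}\label{eq:edge}
\hbar_{v,e}+\hbar_{\bar v,e}=n_e,\qquad \frac{\mu_v}{\ep_{v,e}}+\frac{\mu_{\bar v}}{\ep_{\bar v,e}}=D\cdot C_e.
\end{equation}
So if $\cC_{v,e}=\OS(\zeta,\vartheta)$, then $\cC_{\bar v,e}=\OS(-(-1)^{n_e}\zeta,\pm\vartheta^{-1})$. Reflecting tangles in a horizontal plane and reversing their orientation therefore gives a contravariant monoidal equivalence $\dagger:\cC_{\bar v,e}\to\cC_{v,e}$. It fixes $\bx^\pm$ and sends the braiding of two boxes to $(-1)^{n_e}$ times the inverse braiding. We normalize it by $\cup^\dagger\circ\cup=1$.

By \eqref{eq:edge}, the exponents of an arrow at the two ends add up to an integer. Since arrows are determined by their exponents, $\dagger$ preserves bipartitions. Choose the morphisms $\bar f_\alpha$ at $\bar v$ so that $\bar f_\alpha^\dagger f_\alpha=1$. Then the $f_\gamma$ and $\bar f_\gamma$ are dual bases, so a braid multiplies $\sum_\gamma f_\gamma\otimes\bar f_\gamma$ by the $n_e$th power of its sign. It follows that $K_w=\sum_\gamma s_{f_\gamma}\otimes s_{\bar f_\gamma}$ is a rational function. Its poles are bounded independently of $w$, since the KZ exponents along a diagonal lie in a fixed finite set. Thus
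\begin{equation}\label{eq:Phi}
\Phi_{e,w}=\sum_\gamma Z^v_{f_\gamma}\otimes Z^{\bar v}_{\bar f_\gamma}=(F^v_w\otimes F_w^{\bar v})K_w
\end{equation}
is a multilocal element of $\cW_v\otimes\cW_{\bar v}$ with uniformly bounded poles. It is symmetric if $n_e$ is even and antisymmetric if $n_e$ is odd. By Proposition \ref{prop:local}, the elements $\Phi_{e,w}$ for distinct edges are mutually local.

\subsection{The web algebra}
Put $U=\bigotimes_v\cW_v$, and define the $U$-module $\cW(X,D)$ by \eqref{eq:web}. We call its summands \emph{sectors}. Write $|\nu|=|\nu^+|-|\nu^-|$, and give a sector the parity $\sum_en_e|\nu_e|$. Order the compact edges, and define
\[
\phi_e^\pm(x)=(-1)^{n_e\sum_{f<e}n_f|\nu_f|}\sum_\alpha b^v_\alpha(x)\otimes b^{\bar v}_\alpha(x),
\]
where $\alpha$ runs over the arrows of type $\pm$ out of $\nu_e$. By \eqref{eq:edge}, this is a field with integral powers of $x$. For a set $S$ of compact edges, let $\cW_S$ be the sum of the sectors with $\nu_e=\emptyset$ for $e\notin S$.

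\begin{theorem}\label{thm:gluing}
The fields of $U$ and the fields $\phi_e^\pm$, $e\in S$, make $\cW_S$ a simple vertex superalgebra, which is a conformal extension of $U$. The projection onto $U$ of $\phi_e^{w_1}(x_1)\cdots\phi_e^{w_n}(x_n)\one$ is $\Phi_{e,w}$. Moreover, all assertions of Theorem \ref{intro:gluing} hold.
\end{theorem}

\begin{proof}
By Theorem \ref{thm:vertex}, the sectors are pairwise non-isomorphic simple $U$-modules. Any two adjacent sectors are joined by a nonzero component of some $\phi_e^\pm$. So $\cW_S$ is irreducible under the modes of our fields.

By construction, the vacuum coefficient of any product of these fields is, up to the Koszul sign, an expansion of the vacuum coefficient of
\[
\prod_e\Phi_{e,w_e}\cdot\prod_ku_k(z_k).
\]
By Lemma \ref{lem:dong}, this is a supersymmetric rational function, whose pole along each diagonal is bounded in terms of the two fields involved. So a fixed power of $x-y$ kills the supercommutator of two of our fields inside every vacuum correlation function. By irreducibility, the fields are mutually local.

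They are translation covariant by \eqref{eq:primary}. They are regular on the vacuum, because the correlation functions have no pole at $x_n=0$. The existence theorem for vertex algebras now applies, and irreducibility gives simplicity. The weight of $\phi_e^\pm$ is $h_{v,e}+h_{\bar v,e}=1+\frac12D\cdot C_e$. Finally, $\cW_v$ has central charge $(\mu_v^3+\sigma_2\mu_v)/\sigma_3$, where $\sigma_2,\sigma_3$ are the elementary symmetric functions of the $\ep_{v,e}$. The sum over $v$ is the localization formula for $\int_X(D^3+c_2(X)D)$.
\end{proof}

\subsection{Recognition}
The following two lemmas allow us to identify an algebra with a web algebra.

\begin{lemma}\label{lem:recognition}
Let $F_w$ come from a model of a leg of $\cW$, where $w=(+-)^k$. Let $\Psi=F_w\Gamma$ be a multilocal element of $U'\otimes\cW$, where $\Gamma$ takes values in $H_w$ and has rational matrix coefficients on $U'$. Suppose that $\Psi$ is symmetric, or antisymmetric, under $S_k\times S_k$. Expand $\Gamma$ in a basis of solutions $s_\gamma$ for a bracketing that groups the $k$ pairs. Then $\Psi$ is determined by its symmetry type and by the coefficient $\Gamma_\cup$ of $s_{\cup^{\otimes k}}$.
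\end{lemma}

\begin{proof}
Suppose that $\Gamma_\cup=0$. By Corollary \ref{cor:independent}, $\Gamma$ is equivariant under $S_k\times S_k$, up to sign. Analytic continuation shows that it is killed by all the dual solutions obtained from $\cap^{\otimes k}$ by braiding. These span the dual space, so $\Gamma=0$.
\end{proof}

For $\Psi=\Phi_{e,w}$, the coefficient $\Gamma_\cup$ is the product of $k$ Wilson lines at the other end of $e$.

\begin{lemma}\label{lem:graph}
Let $A,A'$ be vertex superalgebras with nonzero linear maps $\E,\E'$ to a common space, and let $A'$ be simple. Let $S\subseteq A\times A'$ be a subalgebra which projects onto both factors and on which $\E=\E'$. Then $S$ is the graph of a surjective homomorphism $A\to A'$.
\end{lemma}

\begin{proof}
The set of $a'$ with $(0,a')\in S$ is an ideal of $A'$ killed by $\E'$, so it is zero.
\end{proof}

\section{The conifold}\label{sec:conifold}

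Let $C$ be a $(-1,-1)$-curve with $a=D\cdot C\geq0$. Denote its endpoints by $v_1,v_2$, and those of the flopped curve $C'$ by $v_1',v_2'$. After rescaling, there are algebraically independent $\kappa,t$ for which the data are as follows.
\begin{equation}\label{eq:table}
\begin{array}{c|c|c|c}
\text{vertex}&\text{internal weight}&\text{external weights}&\mu_v\\ \hline
v_1&\kappa-1&1,\ -\kappa&a(\kappa-1)-t\\
v_2&1-\kappa&\kappa,\ -1&-t\\
v_1'&\kappa+1&-\kappa,\ -1&-t-a\\
v_2'&-\kappa-1&\kappa,\ 1&a\kappa-t
\end{array}
\end{equation}
By naming the vertices and rescaling suitably, we can make any one of the four external legs the leg of weight $\kappa$.

Let $\cU$ be the algebra obtained by gluing $\cW_{v_1}$ and $\cW_{v_2}$ along $C$, and define $\cU'$ in the same way for $C'$. Put $\cU^+=\cU\otimes\cE(a)$, with the weights of Theorem \ref{intro:flop}. We define a \emph{charge} grading, equal to $|\nu_C|$ minus the fermion number on $\cU^+$, and to $-|\nu_{C'}|$ on $\cU'$. We write $J$ for $J_{v_1}+J_{v_2}$ and for $J_{v_1'}+J_{v_2'}$.

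Here $n_C=-1$. The identity $q^{-\ct(\nu)}s_{\nu^T}=s_\nu$ holds at $(q^{1/2},q^{3/2},\dots)$. So \eqref{eq:onelegchar} and the dual Cauchy formula give
\begin{equation}\label{eq:conifoldchar}
\ch\cU=M(q)^2\prod_{n\geq1}(1+yq^{n+a/2})^n(1+y^{-1}q^{n+a/2})^n,
\end{equation}
where $y$ records the charge. The character of $\cU'$ is obtained by replacing $a$ by $-a$. It equals $\ch\cU^+$.

\subsection{An equivariant translation isomorphism}
Without the compatibility with $V_N^\kappa$, the following is a case of \cite[Theorem 1]{ACF}.

\begin{proposition}\label{prop:urod}
There is an isomorphism
\[
H_a\big(V^\kappa_{N+a}\otimes\cE(N+a)\big)\cong H_a(V^\kappa_{N+a})\otimes\cE(N)\otimes\cE(a)
\]
which matches the subalgebras $V_N^\kappa$, the identity currents $I$ of $V^\kappa_{N+a}$, and the fermion numbers. It preserves conformal weight if the weights on $\cE(a)$ are shifted by $-x_0$.
\end{proposition}

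\begin{proof}
For $a\leq1$ there is nothing to prove. Otherwise the two sides are the cohomologies of one vertex superalgebra for the differentials $d+R_{(0)}$ and $d$. Here $R$ is the sum of the ghosts times the corresponding currents of $\cE(N+a)$. As in \cite[Section 4]{ACF}, we may pass to a subalgebra $C_{\leq0}$ that has finite-dimensional weight spaces and computes both cohomologies. It contains $R$, $I$ and $V_N^\kappa$, and its $d$-cohomology is concentrated in degree $0$.

Let $K\subseteq C_{\leq0}$ consist of the elements of fermion number zero that commute with $I$ and $V_N^\kappa$. These currents generate the tensor product of $V_N^\kappa$ and a nondegenerate Heisenberg algebra, over which $C_{\leq0}$ is semisimple. Hence $H^n(K,d)=0$ for $n\neq0$, and therefore $H^1(K/TK,d)=0$.

The element $R$ lies in $K$, has weight one, and satisfies $dR+\frac12[R,R]=0$ in the Lie superalgebra $K/TK$. Grade $K$ by the action of $x_0$ on $\cE(N+a)$. Then $d$ has degree zero and all components of $R$ have positive degree. The lowest one is a cocycle, so it equals $dy$ for some $y$ of weight one and positive degree. The derivation $y_{(0)}$ is locally nilpotent. Conjugating by $\exp y_{(0)}$ replaces $R$ by another solution, whose lowest component has higher degree. After finitely many steps $R=0$. The resulting automorphism of $C_{\leq0}$ has the required properties.
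\end{proof}

Denote this algebra by $\cQ_N$. The commutant of $V^\kappa_N$ in $\cQ_N$ is $\cU_N'\cong\cU_N\otimes\cE(a)$, where
\[
\cU_N=\T_\cE\big(H_a(V^\kappa_{N+a})\big),\qquad \cU_N'=\T_a\big(V^\kappa_{N+a}\otimes\cE(N+a)\big).
\]

\begin{theorem}\label{thm:conifold}
We have $\cU\cong\lim\cU_N$ and $\cU'\cong\lim\cU'_N$. The resulting isomorphism $\varphi:\cU'\to\cU^+$ preserves weight, charge and $J$. Under these identifications, the subalgebras
\begin{equation}\label{eq:submodels}
V_N^{\kappa-1}\otimes\cE(N)\subseteq\cQ_N,\qquad H_a(V^{\kappa+1}_{N+a})\subseteq\cQ_N
\end{equation}
are models of the leg of weight $\kappa$ at $v_2$ and at $v_2'$, respectively.
\end{theorem}

\begin{proof}
Both $\cU_N$ and $\cU_N'$ have the form
\[
\T(\cP)=\bigoplus_\nu\T(V^\ell_\nu)\otimes P_\nu,
\]
where $\cP$ is a model, of type (b) and (a) respectively. By Proposition \ref{prop:cosets} and \eqref{eq:table}, the limit of the summand $\nu=\emptyset$ is the tensor product of the two vertex algebras $\cW_v$. We choose the identifications so that the top vectors of both factors of the summand $\nu=\bx^+$ are standard. Let $\phi^\pm$ be the top vectors of the summands $\nu=\bx^\pm$. They are odd. Let $\E$ be the projection onto $\nu=\emptyset$.

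The algebra $\cQ_N$ is simple. So is its coset $\T(\cP)$, because the projection onto the coset is linear over it. Hence $\phi^+$ is not in the radical of the pairing between the summands $\bx^+$ and $\bx^-$, and it pairs nontrivially with $\phi^-$. After normalization, $\E(\phi^+(x)\phi^-(y)\one)$ is the tensor product of the two Wilson lines.

Let $\Psi=\E(\phi^{w_1}(x_1)\cdots\phi^{w_n}(x_n)\one)$, with $w=(+-)^k$. The vertex operators of $\T(\cP)$ are the sums $\sum\T(\cY)\otimes\cY'$. So, as in \eqref{eq:trees}, we have $\Psi=\sum_\gamma\tilde Z^\gamma\otimes Z^\gamma$, and the term $\gamma=\cup^{\otimes k}$ is the product of the two-point terms. Thus $\Psi=F_w\Gamma$ with $\Gamma=\sum\tilde Z^\gamma\otimes s_\gamma$. By Corollary \ref{cor:independent}, some maximal minor of $F_w$ is nonzero for almost all $N$. By Cramer's rule, the matrix coefficients of $\Gamma$ are rational functions of bounded degree, so they have a limit. Lemma \ref{lem:recognition} now shows that the limit of $\Psi$ is \eqref{eq:Phi}.

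By Lemma \ref{lem:graph}, $\cU$ is a quotient of a subalgebra of $\lim\cU_N$, and similarly for $\cU'$. By \eqref{eq:mult}, the character of $\lim\cU_N$ is \eqref{eq:conifoldchar}. By Proposition \ref{prop:urod}, that of $\lim\cU'_N$ is $\ch\cU^+=\ch\cU'$. So both are isomorphisms. On both sides the charge is minus the fermion number, and $J=(I'-I)/\kappa$, where $I'$ is the identity current of $V_N^\kappa$. Hence $\varphi$ preserves them.

It remains to check that the fields $\psi^+$ and $G^+$ in \eqref{eq:submodels} are standard. For $\psi^+$ this is the last assertion of Proposition \ref{prop:cosets}. For $G^+$, let $\tilde\Omega$ be the line that it defines in $\cW_{v'_2}$, let $\Omega$ be the standard line of this leg, and let $\Omega_0$ be the line of the internal leg. The fields $\phi^\pm$ commute with $V^\kappa_N$, and the fields $G^\pm$ commute with the coset of $V_{N+a}^{\kappa+1}$. So the argument of Proposition \ref{prop:local} shows that $\Omega_0$ is local with $\tilde\Omega$, once the two-point factors are removed. It is also local with $\Omega$.

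If $G^+$ were not standard, then by Lemma \ref{lem:box}, $\tilde\Omega(y_1,y_2)$ would be obtained from $\Omega(y_2,y_1)$ by $J\mapsto-J$. Their vacuum correlation functions with $\Omega_0$ would then be nonzero rational functions whose ratio is the $\pm2/\mu_{v_2'}$ power of a cross-ratio. This is impossible.
\end{proof}

\begin{example}
For $a=1$, the algebra $\cU_N$ is $\cH$ tensored with the Kazama-Suzuki coset of $V^\kappa_{N+1}\otimes\cE(N)$. By \cite[Section 8]{CKLSS1}, this coset is a quotient of $\cW^{\mathcal N=2}_\infty$, and the two agree in any fixed weight for large $N$. So $\cU$ is $\cH$ tensored with a generic specialization of $\cW_\infty^{\mathcal N=2}$. For other $a$, the algebras $\cU$ and $\cU'$ are generic members of the families denoted by $\cW^{\pm a/2}_{1|1\times\infty}$ in \cite{CKLSS2}.
\end{example}

\subsection{Automorphisms}
A \emph{rotation} of $\cU$ is an automorphism acting by $s^{|\nu_C|}$, for some $s\in\CC^\times$.

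\begin{lemma}\label{lem:aut}
Every automorphism $\alpha$ of $\cU^+$ preserving weight, charge and $J$ is a product of a rotation, a weight-preserving automorphism of $\cE(a)$, and automorphisms $\exp y_{(0)}$. Here $y$ has weight one, and $y_{(0)}$ strictly raises the eigenvalue of $x_0$ on $\cE(a)$.
\end{lemma}

\begin{proof}
Suppose first that $a\geq1$. Let $f^1,\dots,f^{2a}$ be an orthonormal basis of the fermions. We use the auxiliary grading on $\cU^+$ in which they all have weight $\frac12$. It is the sum of the given grading and $x_0$. By \eqref{eq:conifoldchar}, the $f^i$ span the odd vectors of least auxiliary weight. So the leading terms of the $\alpha(f^i)$ define an orthogonal transformation, and after composing with its inverse we have
\[
\alpha(f^i)=f^i+\delta^i+\cdots,
\]
where the $\delta^i$ have auxiliary weight $\frac12+d$ with $d>0$ minimal. They commute with $J$. The OPE relations give $f^i_{(n)}\delta^j+\delta^i_{(n)}f^j=0$ for $n\geq0$. This condition is homogeneous for the operator $\mathsf N=\sum_{i,n\geq0}f^i_{(-n-1)}f^i_{(n)}$, which counts fermion factors. It implies
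\[
\Big(\sum_if^i_{(-1)}\delta^i\Big)_{(0)}f^j=-(\mathsf N+1)\delta^j.
\]
So there is $y$ of weight one and charge zero, commuting with $J$, such that $y_{(0)}f^j=\delta^j$. Composing $\alpha$ with $\exp(-y_{(0)})$ increases $d$. The weight spaces of $\cU^+$ are finite-dimensional, so after finitely many steps $\alpha$ fixes $\cE(a)$. It then restricts to the commutant $\cU$.

Now let $a\geq0$, and let $\alpha$ be an automorphism of $\cU$. By \eqref{eq:conifoldchar}, $\alpha$ rescales $\phi^\pm$, and after a rotation it fixes them. It preserves the span $\mathfrak h$ of $J_{v_1}$ and $J_{v_2}$, and $J$ spans the elements of $\mathfrak h$ that act by zero on $\phi^+$. So $\alpha(J_{v_1})=J_{v_1}+sJ$ for some $s$. Since $\alpha$ is an isometry fixing $J$, and $(J_{v_1},J)\neq0$, we get $s=0$.

The commutant of $\mathfrak h$ has no vectors of weight one, so its weight two space $\mathcal G$ is a commutative algebra. It contains the idempotents $\frac12L_{v_1}$ and $\frac12L_{v_2}$, which have different central charges. If $a\geq1$, they span $\mathcal G$, so $\alpha$ fixes both.

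If $a=0$, then $\dim\mathcal G=3$, and $\varphi$ provides two more idempotents $\frac12L_{v_1'}$ and $\frac12L_{v_2'}$. The four central charges are distinct. On $\mathcal G$, the zero mode of each of the four Virasoro fields has eigenvalues $2$, $0$, and an irrational number by \eqref{eq:weight}. As $1$ is not an eigenvalue, all four idempotents are isolated, and so are $0$ and the unit. If $\alpha$ moved both $L_{v_1}$ and $L_{v_1'}$, there would be ten isolated idempotents, whereas B\'ezout's theorem allows at most eight. So after possibly exchanging $\cU$ and $\cU'$, we may again assume that $\alpha$ fixes $L_{v_1}$ and $L_{v_2}$.

By \eqref{eq:weight}, the commutant of $\mathfrak h$ and $L_{v_2}$ is the algebra $\cW_\infty$ at $v_1$. So $\alpha$ rescales its primary field $W$ of weight three. Since $W_0$ acts on $\phi^+$ by a nonzero scalar, $\alpha$ fixes $W$. The same holds at $v_2$. Thus $\alpha$ fixes a set of generators of $\cU$.
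\end{proof}

\section{Flop invariance}\label{sec:flop}

We keep the notation of Section \ref{sec:conifold}. The compact edges $e\neq C$ of $X$ correspond to the compact edges $e\neq C'$ of $X'$. Put
\[
A_0=\cW_{\{C\}}\otimes\cE(a),\qquad A_e=\cW_{\{C,e\}}\otimes\cE(a),\qquad A=\cW(X,D)\otimes\cE(a).
\]
Let $A_0',A_e',A'$ be the corresponding algebras for $X'$, without the factor $\cE(a)$. Let $\E$ denote the projections onto $A_0$ and $A_0'$. The algebra $A_0$ is the tensor product of $\cU^+$ and the $\cW_v$ at the remaining vertices. So an isomorphism $\cU'\to\cU^+$ gives an isomorphism $A_0'\to A_0$. We say that it \emph{extends along $e$} if it extends to a graded isomorphism $A_e'\to A_e$ commuting with $\E$.

\subsection{One external leg}
Let $\mathbb B^\pm$ be the limit of the multiplicity space of $V^\kappa_{\bx^\pm}$ in $\cQ_N$. It is a $\cU^+$-module with finite-dimensional weight spaces, and it contains the vectors $\psi^\pm$ and $G^\pm$ of the two models \eqref{eq:submodels}.

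\begin{lemma}\label{lem:generate}
The module $\mathbb B^\pm$ is generated by $\psi^\pm$, and also by $G^\pm$.
\end{lemma}

\begin{proof}
We treat $\mathbb B^+$. Let $b^\pm$ be either pair, let $p\in\mathbb B^+$, and let $\ell$ be a homogeneous functional vanishing on $\cU^+b^+$. Project $p(x)b^-(y)b^+$ to the primary vectors of type $\bx^+$, pass to the limit, and apply $\ell$. This gives a rational function $\varrho$ with values in the dual of the two-dimensional space of Lemma \ref{lem:homfly}.

As in \eqref{eq:trees}, pair $\varrho$ with the KZ solution in which the first two factors fuse to the vacuum. The result is $\ell(Y(\cY(p,x-y)b^-,y)b^+)=0$. Since the monodromy is irreducible, $\varrho=0$. Now pair $\varrho$ with the solution in which the last two factors fuse to the vacuum. The leading term of $\cY(b^-,y)b^+$ is a nonzero multiple of $\one$, so $\ell(p)=0$.
\end{proof}

\begin{proposition}\label{prop:extend}
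Let $e$ be a compact edge adjacent to $C$. Then every isomorphism $\cU'\to\cU^+$ preserving weight, charge and $J$ extends along $e$.
\end{proposition}

\begin{proof}
Arrange \eqref{eq:table} so that $e$ is the leg of weight $\kappa$, and let $u$ be its other endpoint. Let $\varphi$ be the isomorphism of Theorem \ref{thm:conifold} for this arrangement, and use it to identify $\cU'$ with $\cU^+$. Let $F_w$ and $F_w'$ be the multilocal elements of the two models \eqref{eq:submodels}. Both are now multilocal elements of $\cU^+$, obtained by projecting products of fields in $\cQ_N$ onto the coset.

By Lemma \ref{lem:generate}, there are homogeneous combinations $\xi^\pm$ of modes of $\cU^+$ with $\xi^\pm\psi^\pm=G^\pm$. They are odd. Up to Koszul signs, $F_w'$ is obtained from $F_w$ by taking the descendant $\xi^{w_k}$ at each point. Put $\tilde\phi^\pm=\xi^\pm\phi_e^\pm\in A_e$. The projection $\E$ is $A_0$-linear, and descendants are linear over functions. So for $w=(+-)^k$, equation \eqref{eq:Phi} gives
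\[
\E\big(\tilde\phi^{w_1}(x_1)\cdots\tilde\phi^{w_n}(x_n)\one\big)=(\pm1)^k\,(F'_w\otimes F^u_w)K_w.
\]
We apply Lemma \ref{lem:recognition} at the vertex $u$. The coefficient $\Gamma_\cup$ of the right side is the product of $k$ Wilson lines at $v_2'$, times the $k$th power of a nonzero constant. We absorb this constant into $\tilde\phi^-$. The flop changes $n_e$ by one, so $\tilde\phi^\pm$ has the same parity as the generator $\phi_e'^\pm$ of $A_e'$. Hence the right side is the element $\Phi'_{e,w}$ for $X'$.

Next, if a combination $\eta$ of modes of $\cU^+$ kills $\psi^\pm$, the corresponding descendant of $F_w$ vanishes. Then $\eta\phi_e^\pm$ has zero correlation functions with the generators of the simple algebra $A_e$, so it is zero. Thus $\cU^+\phi_e^\pm$ is a quotient of $\mathbb B^\pm$. By Lemma \ref{lem:generate}, it is generated by $\tilde\phi^\pm$. So $A_e$ is generated by $A_0$ and $\tilde\phi^\pm$, and Lemma \ref{lem:graph} gives an isomorphism $A_e'\to A_e$ with $\phi_e'^\pm\mapsto\tilde\phi^\pm$. It is graded, since $\xi^\pm$ raises the weight by $a/2$ and $D'\cdot C_e'=D\cdot C_e+a$. So $\varphi$ extends along $e$.

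Any other isomorphism as in the statement differs from $\varphi$ by an automorphism as in Lemma \ref{lem:aut}. Rotations and automorphisms of $\cE(a)$ clearly extend to $A_e$. The derivation $y_{(0)}$ is locally nilpotent on $A_0$. It is also locally nilpotent on $\cU^+\phi_e^\pm$, which has finite-dimensional weight spaces. So it is locally nilpotent on $A_e$, and $\exp y_{(0)}$ extends as well. All these extensions preserve the weight and commute with $\E$.
\end{proof}

\subsection{The whole web}

\begin{theorem}\label{thm:flop}
There is an isomorphism of graded vertex superalgebras $\cW(X',D')\cong\cW(X,D)\otimes\cE(a)$.
\end{theorem}

\begin{proof}
Fix one isomorphism $\varphi:\cU'\to\cU^+$ from Theorem \ref{thm:conifold}. It extends along the compact edges adjacent to $C$ by Proposition \ref{prop:extend}. It extends along the other compact edges trivially, since then $\cU^+$ is a tensor factor of $A_e$. Let $\varphi_e:A_e'\to A_e$ be the extensions.

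Let $e_1,\dots,e_r$ be distinct edges different from $C$, and let $p_k\in A_{e_k}$. We claim that
\begin{equation}\label{eq:independence}
\E\big(Y(p_1,z_1)\cdots Y(p_r,z_r)\one\big)=Y(\E p_1,z_1)\cdots Y(\E p_r,z_r)\one.
\end{equation}
Indeed, $\E$ is the product of the projections $\E_e$ onto the sectors with $\nu_e=\emptyset$. The fields of $A_f$ do not change $\nu_e$ for $e\neq f,C$, so they commute with $\E_e$. We may therefore replace $p_r$ by $\E p_r\in A_0$. Using locality to move each of the other fields to the right, we replace them in turn. The same formula holds in $A'$.

Let $S\subseteq A'\times A$ be the subalgebra generated by the graphs of the $\varphi_e$ and of the isomorphism $A_0'\to A_0$. It projects onto both factors. By locality and associativity, the value of $\E$ on any product of elements of the $A_e$ is determined by the functions \eqref{eq:independence}. Since the $\varphi_e$ agree on $A_0'$ and commute with $\E$, the two projections $\E$ agree on $S$. Both $A$ and $A'$ are simple, so $S$ is the graph of an isomorphism by Lemma \ref{lem:graph}.
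\end{proof}

\end{document}
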